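\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfQ}{\mathsf Q}
\newcommand{\bW}{\mathbf W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
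\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\ov}{\overline}
\newcommand{\Res}{\operatorname{Res}}

\title[$(q,t)$-Cartan matrix and deformed $\cW$-algebras]{The $(q,t)$-Cartan matrix and deformed $\cW$-algebras of arbitrary finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Frenkel and Reshetikhin defined the deformed $\cW$-algebra of a simple Lie algebra as the joint kernel of screening operators built from the $(q,t)$-Cartan matrix. We determine this kernel in \emph{every} finite type. It has a basis indexed by dominant differential monomials, and it is generated by one field for each node of the Dynkin diagram. We then prove that it interpolates as predicted. At $t=1$, at $q=1$ and at $q=e^{\pi\sqrt{-1}/r}$ it yields, respectively, the Grothendieck ring of the quantum affine algebra, the virtual Grothendieck ring of the $t$-quantized Cartan matrix, and the Grothendieck ring of the Langlands dual quantum affine algebra. Its conformal limit is the whole principal $\cW$-algebra.
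\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

Fix a finite-dimensional simple Lie algebra $\g$ with Cartan matrix $\sfC=(\sfc_{i,j})_{i,j\in I}$ and lacing number $r$. Frenkel and Reshetikhin \cite{FR98} used a two-parameter deformation $\sfC(q,t)$ of $\sfC$ to define the \emph{deformed $\cW$-algebra} $\bW_{q,t}(\g)$. It consists of the normally ordered differential polynomials in certain vertex operators $Y_i(zq^at^b)^{\pm1}$ which commute with the \emph{screening operators}. Such a definition does not by itself produce a single non-constant field. They conjectured \cite[Conjecture 1]{FR98} that each $i\in I$ gives a field $T_i(z)=Y_i(z)+\cdots$ whose terms, at $t=1$, enumerate the weights of the $i$-th fundamental module of the quantum affine algebra $U_q'(\hg)$. They also predicted that $\bW_{q,t}(\g)$ deforms the principal $\cW$-algebra $\cW_\beta(\g)$, and that it \emph{interpolates} between the Grothendieck ring $K(\mathscr C_{\hg})$ of finite-dimensional $U'_q(\hg)$-modules and the corresponding ring for the Langlands dual ${}^L\hg$.

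The specializations of the matrix have since become standard tools. The matrix $\sfC(q,1)$ underlies the theory of $q$-characters \cite{FR99,FM01}. Kashiwara and Oh \cite{KO22,KO23} studied the \emph{$t$-quantized Cartan matrix} $\sfC(1,t)$, and showed that its inverse records the invariants of R-matrices between the cuspidal modules over quiver Hecke algebras attached to a Dynkin quiver. The character ring of $\sfC(1,t)$ is the \emph{virtual Grothendieck ring} $\mathfrak K(\g)$ of folded characters \cite{FHR22,KO22}; see \cite{JO26,Oh26} for recent work. The expected picture, with $\epsilon=e^{\pi\sqrt{-1}/r}$, is
\begin{equation}\label{eq:picture}
\begin{array}{ccccc}
&&\cW_\beta(\g)&&\\
&&\big\uparrow\rlap{$\scriptstyle\, t=q^\beta,\ q\to1$}&&\\
\mathfrak K(\g)&\xleftarrow{\ q=1\ }&\bW_{q,t}(\g)&\xrightarrow{\ t=1\ }&K(\mathscr C_{\hg})\\
&&\big\downarrow\rlap{$\scriptstyle\, q=\epsilon$}&&\\
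&&K(\mathscr C_{{}^L\hg}).&&
\end{array}
\end{equation}

The object in the middle is much less understood than the four around it. Generating fields were constructed in type $A$ in \cite{AKOS96,FF96a}, for the first node in classical types in \cite{FR98}, and in rank two in \cite{BP98}. Nekrasov's $qq$-characters \cite{Nek16}, given in simply-laced types by integrals over quiver varieties, were interpreted as such fields by Kimura and Pestun \cite{KP18a}. They proposed a non simply-laced version in \cite{KP18b}; see also \cite{Kim20,FJM22}. The construction of the $T_i$ in simply-laced types should be credited to these works. In another direction, Frenkel and Hernandez \cite{FH11} introduced a commutative model of $\bW_{q,t}(\g)$, refined in \cite{FHR22}, in which the coefficients are replaced by formal symbols adapted to the interpolation. To our knowledge, neither the whole kernel of the screening operators nor its degenerations have been determined in general.

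In this paper we establish \eqref{eq:picture} for the algebra $\bW_{q,t}(\g)$ itself, in all types. A monomial in the $Y_i(zq^at^b)^{\pm1}$ and the derivatives of the $Y_i(zq^at^b)$ is called \emph{dominant} if it involves no negative power.

\smallskip
\noindent\textbf{Main Theorem}\;(Theorems \ref{thm:kernel}, \ref{thm:basis}, \ref{thm:limits}, \ref{thm:conformal} and Corollary \ref{cor:gen}). Let $\g$ be of any finite type, and let $q,t$ be generic.
\begin{enumerate}[{\rm (a)}]
\item The two families of screening operators have the same kernel. For each dominant monomial $M$, there is a unique field in $\bW_{q,t}(\g)$ whose dominant part is $M$, and these fields form a basis.
\item The fields $T_i$ attached to $M=Y_i(z)$ generate $\bW_{q,t}(\g)$ under operator products.
\item $T_i$ is regular at $t=1$, and its limit is the $q$-character of the $i$-th fundamental module. The limit of $\bW_{q,t}(\g)$ is the differential algebra generated by $K(\mathscr C_{\hg})$.
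\item $T_i$ is regular at $q=1$, and its limit is the $i$-th fundamental folded character. The limit of $\bW_{q,t}(\g)$ is the differential algebra generated by $\mathfrak K(\g)$.
\item If $r>1$, the limit of $\bW_{q,t}(\g)$ at $q=\epsilon$ contains $K(\mathscr C_{{}^L\hg})$ as the subspace of Laurent polynomials in certain explicit variables.
\item For generic $\beta$, the limit $q\to1$, $t=q^\beta$ of $\bW_{q,t}(\g)$ is the whole principal $\cW$-algebra.
\end{enumerate}
\smallskip

In \cite[Conjecture 1]{FR98} the limit at $t=1$ is described term by term. We prove it for the field as a whole, and make no claim on the individual coefficients (see \S\ref{subsec:end}).

The main obstacle is that operator products have poles, which force derivatives into the fields. We let finitely supported distributions act on the rank one $qq$-character of \cite{Nek16,KP18a}. This gives a description of the kernel of one screening operator that is stable under degeneration. The rest follows from three ideas: the reduction to rank two, which we adapt from Hernandez's construction of $(q,t)$-characters \cite{H04}; the right-negativity of Frenkel and Mukhin \cite{FM01}; and, for (f), a count of dimensions. The only computations by type are those for $A_2$, $B_2$ and $G_2$.

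Section \ref{sec:back} fixes the definitions. Section \ref{sec:one} treats a single screening operator, and Section \ref{sec:two} a pair of them. In Section \ref{sec:basis} we prove the basis theorem. Section \ref{sec:spec} deals with the three specializations, and Section \ref{sec:conf} with the conformal limit.

\begin{convention}
All fields of coefficients have characteristic zero. Our $(q,t)$ is the $(q^{-1},t^{-1})$ of \cite{FR98}, so that the limit at $t=1$ agrees with the usual convention for $q$-characters.
\end{convention}

\section{Backgrounds}\label{sec:back}

\subsection{Finite Cartan data}
Let $\alpha_i$, $h_i$ and $\varpi_i$ be the simple roots, simple coroots and fundamental weights, so that $\sfc_{i,j}=\langle h_i,\alpha_j\rangle$. Let $\mathsf P$ be the weight lattice with the dominance order, and $\mathsf W$ the Weyl group. Put $\sfd_i=(\alpha_i,\alpha_i)/2\in\{1,r\}$ and $q_i=q^{\sfd_i}$. Note that $-\sfc_{i,j}\le\sfd_j$ for $i\ne j$. The matrix $\sfC(q,t)$ has diagonal entries $q_it^{-1}+q_i^{-1}t$ and off-diagonal entries $-[-\sfc_{i,j}]_q$. We write
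\[
\upsilon_j=q_jt^{-1},\qquad \hbar_j=\upsilon_j^2 .
\]

\subsection{Fields}
A \emph{datum} is a field $\K$ with a subgroup $\Gamma\subset\K^\times$ and elements $q,t\in\Gamma$ such that $\hbar_j^2\neq1$ for all $j$. The \emph{generic datum} is $\K=\C(q,t)$, $\Gamma=q^\Z t^\Z$. For any datum, consider the commutative algebra
\[
\cY=\K\bigl[\,Y_i(a)^{\pm1},\ Y_i^{(n)}(a)\bigm| i\in I,\ a\in\Gamma,\ n\ge1\,\bigr],
\]
with the derivation $\partial$ such that $Y_i^{(n)}(a)=\partial^nY_i(a)$. Here $Y_i^{(n)}(a)$ stands for $(z\partial_z)^nY_i(za)$, and the product for the normally ordered product. Accordingly we write $Y_i(ae^x)=\sum_nY_i^{(n)}(a)x^n/n!$. The columns of $\sfC(q,t)$ define
\begin{equation}\label{eq:A}
A_j(a)=Y_j(a\upsilon_j)\,Y_j(a\upsilon_j^{-1})\prod_{i\ne j}\ \prod_{s=1}^{-\sfc_{i,j}}Y_i(aq^{1-\sfc_{i,j}-2s})^{-1}.
\end{equation}

We give $Y_i^{(n)}(a)$ the weight $\varpi_i$, so that $A_j(a)$ has weight $\alpha_j$. The \emph{$j$-degree} of a weight $\mu$ is $\langle h_j,\mu\rangle$. We say that $F$ has \emph{top} $D$ if $D$ is homogeneous of some weight $\mu$ and all weights of $F-D$ are $<\mu$. The \emph{content} of a monomial is obtained by replacing each $Y_i^{(n)}(a)$ with $Y_i(a)$.

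A monomial is \emph{$j$-dominant} if it contains no negative power of any $Y_j(a)$. Let $\cP_j$ be the span of the $j$-dominant monomials and $\cP=\bigcap_j\cP_j$. The \emph{dominant part} of $F$ is its projection to $\cP$ along the other monomials. Let $\cY_{\hat\jmath}\subset\cP_j$ be the subalgebra in which $Y_j$ and its derivatives do not occur.

\subsection{Screening operators}
Take the generic datum and $j\in I$. Put $(\kappa,\lambda)=(q_j,t^{-1})$ for the sign $+$ and $(\kappa,\lambda)=(t^{-1},q_j)$ for the sign $-$. In both cases $\kappa\lambda=\upsilon_j$. Set
\[
f(u)=\frac{1-\lambda u}{\lambda-u}.
\]
Let $\sigma_w\colon\cY\to\cY\otimes\K(w)$ be the algebra homomorphism which fixes $\cY_{\hat\jmath}$ and replaces $Y_j(u)$ with $f(w/u)Y_j(u)$, as a Taylor series at each $u=a\in\Gamma$. Let $\cM$ be the $\cY$-module generated by symbols $\partial^nS(a)$, subject to
\begin{equation}\label{eq:S}
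S(a\kappa)=A_j(a)\,S(a\kappa^{-1})
\end{equation}
and its derivatives. It is free on the $\partial^nS(a)$ with $a$ in a set of representatives of $\Gamma/\kappa^{2\Z}$. Expanding $S(w)$ in a Taylor series at each pole, define
\begin{equation}\label{eq:screen}
\sfS_j^\pm(F)=\sum_{a\in\Gamma}\Res_{w=a}\ \sigma_w(F)\,S(w)\,\frac{dw}{w}\ \in\cM .
\end{equation}

\begin{definition}[\cite{FR98}]
$\bW_{q,t}(\g)=\bigcap_{j\in I}\ker\sfS_j^+$.
\end{definition}

This is the definition of \cite{FR98} in algebraic form, up to the normalization of zero modes. Indeed, $f$ is the contraction of $Y_j$ with the screening current $S_j^\pm(w)$, and \eqref{eq:S} is the difference equation of that current. By Wick's theorem, \eqref{eq:screen} is the commutator of $F$ with the screening operator.

\subsection{Expansions}
An \emph{expansion} from one datum to a second datum $(\ov\K,\ov\Gamma,\bar q,\bar t)$ is an embedding $\iota\colon\K\to\ov\K((h))$ which sends each $a\in\Gamma$ to a power series with constant term $\bar a\in\ov\Gamma$, the parameters $\bar q,\bar t$ being the constant terms of $q,t$. Objects attached to the second datum carry a bar. Writing $\iota(a)=\bar ae^{x(h)}$ and using Taylor's formula, we obtain a homomorphism $\iota\colon\cY\to\ov\cY((h))$. It preserves weights, and it acts on contents by $a\mapsto\bar a$. We call $F$ \emph{regular} if $\iota(F)\in\ov\cY[[h]]$. Its \emph{limit} is then the constant term.

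For example, we may adjoin an indeterminate $z$ to $\K$ and $\Gamma$, and then expand by $z=ae^h$ with $a\in\Gamma$. The resulting coefficients are called the \emph{Laurent coefficients at $z=a$}.

Formula \eqref{eq:screen} is compatible with expansions, because the sum of the residues at all poles tending to $\bar a$ expands to the residue at $\bar a$ of the expanded integrand.

\section{Rank one}\label{sec:one}
Fix $j\in I$ and a datum. In this section we drop the index $j$ from $Y_j,A_j,\upsilon_j,\hbar_j$.

\subsection{Blocks}
The function
\begin{equation}\label{eq:cS}
\cS(u)=\cS_j(u)=\frac{(1-q_j^2u)(1-t^{-2}u)}{(1-u)(1-\hbar u)}
\quad\text{satisfies}\quad \cS(u)=\cS(\hbar^{-1}u^{-1}).
\end{equation}
For $J\subset\{1,\dots,n\}$ put $c_J=\prod_{p\in J,\,p'\notin J}\cS(z_p/z_{p'})$, and set
\[
E_n=Y(z_1)\cdots Y(z_n)\sum_Jc_J\prod_{p\in J}A(\upsilon z_p)^{-1},\qquad
\Delta_n=\prod_{p\ne p'}(z_{p'}-\hbar z_p).
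\]
Note that $K(z)=Y(z)Y(\hbar z)A(\upsilon z)^{-1}$ does not involve $Y_j$.

\begin{lemma}\label{lem:res}
At every $\mathbf a\in\Gamma^n$, the substitution $z_p=a_pe^{x_p}$ makes $\Delta_nE_n$ a power series in $x_1,\dots,x_n$ over $\cY$. On the hyperplane $z_2=\hbar z_1$ we have
\begin{equation}\label{eq:res}
\Delta_nE_n=g_n\cdot K(z_1)\cdot(\Delta_{n-2}E_{n-2})(z_3,\dots,z_n),
\end{equation}
where $g_n\in\Z[q^{\pm1},t^{\pm1}][z_1,z_3,\dots,z_n]$.
\end{lemma}

\begin{proof}
The expression $\Delta_nE_n$ is symmetric and has at most simple poles, along $z_p=z_{p'}$. Hence it has no pole. On $z_2=\hbar z_1$ only the terms with $1\in J$ and $2\notin J$ survive. An index $p\ge3$ interacts with $1$ and $2$ through $\cS(z_p/z_2)$ if $p\in J$, and through $\cS(z_1/z_p)$ if $p\notin J$. These factors are equal by \eqref{eq:cS}, which gives \eqref{eq:res}. The denominator of $\cS(z_1/z_p)$ is cancelled by the factors $z_p-\hbar z_1$ and $z_2-\hbar z_p=\hbar(z_1-z_p)$ of $\Delta_n$. The remaining denominator $z_2-z_1$ of $\cS(z_1/z_2)$ is cancelled by $z_1-\hbar z_2=(1-\hbar^2)z_1$.
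\end{proof}

A \emph{distribution} in $n$ variables is a finite linear combination of Taylor coefficients at points of $\Gamma^n$. Let $\cD_n$ be the space of distributions with coefficients in $\cY_{\hat\jmath}$. Functions act on it by $(gD)(\phi)=D(g\phi)$. We use two facts.
\begin{enumerate}[{\rm (D1)}]
\item $D\mapsto D(Y(z_1)\cdots Y(z_n))$ is a bijection from the symmetric elements of $\cD_n$ onto the part of $\cP_j$ of $j$-degree $n$.
\item Multiplication by $\Delta_n$ is surjective on the distributions at each point. Its kernel is spanned by direct images of distributions on the hyperplanes $z_{p'}=\hbar z_p$.
\end{enumerate}
The first is clear. The second is dual to the fact that, in each completed local ring, the ideal $(\Delta_n)$ is non-zero and is the intersection of the ideals of the hyperplanes. These hyperplanes are distinct since $\hbar^2\ne1$.

\begin{definition}
A \emph{block of size $n$} is an element $D(\Delta_nE_n)$ with $D\in\cD_n$. We denote by $\cK_j$ the span of all blocks, and set $\cW=\bigcap_{j\in I}\cK_j$.
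\end{definition}

The space $\cK_j$ is a $\cY_{\hat\jmath}$-module, and it is graded by $\mathsf P/\Z\alpha_j$.

\begin{example}
Write $\cS(e^x)=-c/x+c_0+O(x)$ and $B=A(\upsilon a)^{-1}$. Then $E_2(a,a)=Y(a)^2(1+2c_0B-c\,\partial B+B^2)$. So derivatives occur even when the top has none.
\end{example}

\begin{proposition}\label{prop:one}\hfill
\begin{enumerate}[{\rm (i)}]
\item Let $M$ be a $j$-dominant monomial of content $m$, whose factors involving $Y_j$ lie at the points $a_1,\dots,a_n$. There is a block with top $M$ all of whose monomials have contents of the form $m\prod_{p\in J}A(\upsilon a_p)^{-1}$.
\item Let $0\ne F\in\cK_j$, and let $n$ be its largest $j$-degree. Then $F$ is a sum of blocks of size at most $n$. Its component of $j$-degree $n$ lies in $\cP_j$, and all its $j$-degrees lie in $[-n,n]$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $M=D(\prod_pY(z_p))$ with $D$ supported at $\mathbf a$. By (D2), $D=\Delta_nD'$ with $D'$ supported at $\mathbf a$. Take $D'(\Delta_nE_n)$.

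(ii) Write $F=\sum_{m\le N}D_m(\Delta_mE_m)$ with $N$ minimal and each $D_m$ symmetric. The component of $j$-degree $N$ is $(\Delta_ND_N)(\prod_pY(z_p))\in\cP_j$. If it vanishes, then $\Delta_ND_N=0$ by (D1). By (D2) and \eqref{eq:res}, $D_N(\Delta_NE_N)$ is then zero or a block of size $N-2$, contrary to minimality. Hence $N=n$, and the assertions follow.
\end{proof}

Applying (ii) to each class in $\mathsf P/\Z\alpha_j$, we obtain the following.

\begin{corollary}\label{cor:top}
If $\mu$ is a maximal weight of $F\in\cK_j$, then the component $F_\mu$ lies in $\cP_j$. Hence a non-zero element of $\cW$ has a non-zero dominant part.
\end{corollary}

If $q_j^2=1$ or $t^2=1$, then $\cS=1$. By (D2), in this case
\begin{equation}\label{eq:classical}
\cK_j=\cY_{\hat\jmath}\bigl[\partial^nX(a)\bigm| n\ge0,\ a\in\Gamma\bigr],\qquad X(a)=Y(a)\bigl(1+A(\upsilon a)^{-1}\bigr).
\end{equation}

\subsection{Degeneration of blocks}

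\begin{proposition}\label{prop:deg}
Let $\iota$ be an expansion and $F\in\cK_j$. Then the leading coefficient of $\iota(F)$ lies in $\ov\cK_j$. If $\iota(q)$ and $\iota(t)$ are constant, then all coefficients of $\iota(F)$ lie in $\ov\cK_j$.
\end{proposition}

\begin{proof}
Form $\Delta_mE_m$ with the parameters $\iota(q),\iota(t)$. Lemma \ref{lem:res} holds over $\ov\K[[h]]$, with the same proof. Let $\widehat\cK\subset\ov\cY[[h]]$ be the set of finite sums $\sum_mD_m(\Delta_mE_m)$ with $D_m\in\ov\cD_m[[h]]$. By Taylor's formula, $\iota(F)\in h^{-k}\widehat\cK$ for some $k$. This already proves the second assertion. The reduction of $\widehat\cK$ modulo $h$ is $\ov\cK_j$. So it remains to prove that
\[
\widehat\cK\cap h\ov\cY[[h]]=h\widehat\cK .
\]
Let $G=\sum_{m\le N}D_m(\Delta_mE_m)$ vanish modulo $h$, with each $D_m$ symmetric. As above, the reduction of $D_N$ is killed by $\ov\Delta_N$. It is therefore a sum of direct images of distributions on the hyperplanes $z_{p'}=\bar\hbar z_p$. Take instead the direct images of the same distributions on the hyperplanes $z_{p'}=\iota(\hbar)z_p$. Their sum $D'\in\ov\cD_N[[h]]$ is congruent to $D_N$ modulo $h$. By \eqref{eq:res}, $D'(\Delta_NE_N)$ can be rewritten with size $N-2$. Thus, modulo $h\widehat\cK$, we can lower $N$. We conclude by induction.
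\end{proof}

\subsection{The kernel of a screening operator}

\begin{theorem}\label{thm:kernel}
For the generic datum, $\ker\sfS_j^+=\cK_j=\ker\sfS_j^-$. In particular $\bW_{q,t}(\g)=\cW$.
\end{theorem}

\begin{proof}
Fix a sign and write $\sfS=\sfS_j^\pm$.

\smallskip\noindent
(1) We show $\cK_j\subset\ker\sfS$. Since $\sfS$ is $\cY_{\hat\jmath}$-linear and compatible with expansions, it suffices to prove $\sfS(E_n)=0$ for indeterminates $z_1,\dots,z_n$. Fix $p\notin J$ and put
\[
\varphi(w)=\prod_{b\notin J\cup\{p\}}f(w/z_b)\prod_{b\in J}f(w/\hbar z_b)^{-1}.
\]
The map $\sigma_w$ multiplies the term $J$ by $\varphi(w)f(w/z_p)$, which has a simple pole at $w=\lambda z_p$. It multiplies the term $J\cup\{p\}$ by $\varphi(w)f(w/\hbar z_p)^{-1}$, which has a simple pole at $w=\kappa^2\lambda z_p$. The residues of $f(u)du/u$ and $f(u)^{-1}du/u$ at their poles in $\K^\times$ are $\pm(\lambda-\lambda^{-1})$. Moreover, $A(\upsilon z_p)^{-1}S(\kappa^2\lambda z_p)=S(\lambda z_p)$ by \eqref{eq:S}. So the two residues cancel provided that
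\[
c_{J\cup\{p\}}/c_J=\varphi(\lambda z_p)/\varphi(\kappa^2\lambda z_p).
\]
This follows from \eqref{eq:cS} and the identity $f(\lambda u)/f(\kappa^2\lambda u)=\cS(u)$. Every pole of every term occurs in exactly one such pair.

\smallskip\noindent
(2) Consider the expansion $\lambda=e^h$ which fixes $\kappa$. That is, we let $t\to1$ or $q\to1$ according to the sign. We have $f(u)=1-h\frac{1+u}{1-u}+O(h^2)$. Hence $\sfS=2h\,\sfS_0+O(h^2)$, where $\sfS_0$ is the $\ov\cY_{\hat\jmath}$-linear derivation with $\sfS_0(\partial^nY(a))=\partial^n(Y(a)S(a))$. We claim that $\ker\sfS_0\subset\ov\cK_j$.

Let $\sfS_0(G)=0$. The points at which $Y$ occurs in $G$ lie in finitely many strings $a_0,\dots,a_m$ with $a_{s+1}=\kappa^2a_s$, one string in each coset of $\kappa^{2\Z}$. Let $B\subset\ov\cK_j$ be generated over $\ov\cY_{\hat\jmath}$ by the $\partial^nX(a_s)$ with $s<m$, for all these strings. We have
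\[
Y(a_s)=X(a_s)-K(a_s)/Y(a_{s+1}).
\]
So the variables $\partial^nY(a_m)$ are algebraically independent over $B$, and $G$ is a rational function of them over $B$. The derivation $\sfS_0$ kills $B$, and it sends these variables to linearly independent elements. Hence $G$ lies in the fraction field of $B$.

Put $p_{m+1}=1$, $p_m=Y(a_m)$ and $p_s=X(a_s)p_{s+1}-K(a_s)p_{s+2}$, so that $Y(a_s)=p_s/p_{s+1}$. Since the $K(a_s)$ are units, each $p_s$ is a polynomial in $Y(a_m)$ whose coefficients generate the unit ideal of $B$. The same is then true for any product $Q$ of the $p_s$. For a suitable $Q$, the element $GQ$ is a polynomial over $B$ in the $\partial^nY(a_m)$.  It follows that $G\in B$, which proves the claim.

\smallskip\noindent
(3) Let $0\ne F\in\ker\sfS$. Let $n$ be its largest $j$-degree, and $P$ its component of $j$-degree $n$. By (2), the leading coefficient $G$ of $\iota(F)$ lies in $\ov\cK_j$. So $G$ is a sum of blocks of size at most $n$. Since $\ov\K\subset\K$ and $\ov\Gamma\subset\Gamma$, the same distributions define a regular element of $\cK_j$ with limit $G$. Subtracting a scalar multiple of it from $F$, we stay in $\ker\sfS$ and raise the order in $h$, while $P$ changes by an element of $\cP_j$. Repeating this, we find that $\iota(P)\in\ov\cP_j((h))$.

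We deduce that $P\in\cP_j$. Substitute for each $Y_k(u)$ a polynomial $y_k(u)$ of large degree with indeterminate coefficients. This commutes with $\iota$. By Hermite interpolation, the variables $\partial^mY_k(a)$ occurring in $P$ become linearly independent linear forms in these coefficients. Let $L$ be the field generated over $\ov\K$ by the coefficients of the $y_k$ with $k\ne j$. Every coefficient of $\iota(P)$ becomes a homogeneous polynomial of degree $n$ over $L$ in the coefficients of $y_j$. Hence the rational function obtained from $P$ is a polynomial in the coefficients of $y_j$ over $L((h))$. By the independence of the linear forms, $P$ involves no negative power of any $Y(a)$.

In particular $n\ge0$. By Proposition \ref{prop:one}(i) and (1), we can remove $P$ by subtracting an element of $\cK_j$. Induction on $n$ gives $F\in\cK_j$.
\end{proof}

\section{Rank two cases}\label{sec:two}
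In this section and the next, the datum is generic.

\begin{proposition}\label{prop:two}
Let $s\ne l$ be in $I$. Every non-zero homogeneous element of $\cP_s\cap\cP_l$ is the top of an element of $\cK_s\cap\cK_l$.
\end{proposition}

Let $\cY'$ be the subalgebra in which neither $Y_s$ nor $Y_l$ occurs. Then $\cK_s\cap\cK_l$ is a $\cY'$-module, so it is enough to treat monomials in the $\partial^nY_s(a)$ and $\partial^nY_l(a)$. If $\sfc_{s,l}=0$, then $A_s$ does not involve $Y_l$, nor $A_l$ involve $Y_s$, and the product of an $s$-block and an $l$-block does the job. So we assume that $s$ and $l$ are adjacent and that $\sfd_s\le\sfd_l$.

\subsection{The first field}
Let $z$ be an indeterminate, and abbreviate the point $zq_s^at^{-b}$ by $(a,b)$. Put $m_1=Y_s(0,0)$. We obtain $m_2,m_3,\dots$ by dividing successively by the listed monomials $A$, and we record the results up to units of $\cY'$. The resulting fields are the ones known from \cite{FR98,BP98}.

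\smallskip\noindent
\emph{$A_2$-case.} Divide by $A_s(1,1)$, $A_l(2,2)$:
\[
m_2=Y_s(2,2)^{-1}Y_l(1,1),\qquad m_3=Y_l(3,3)^{-1}.
\]
Set $T(z)=m_1+m_2+m_3$. It splits into the $s$-blocks $(m_1,m_2),(m_3)$, and into the $l$-blocks $(m_1),(m_2,m_3)$.

\smallskip\noindent
\emph{$B_2$-case.} Divide by $A_s(1,1)$, $A_l(3,2)$, $A_s(5,3)$:
\[
m_2=Y_s(2,2)^{-1}Y_l(1,1),\quad m_3=Y_l(5,3)^{-1}Y_s(4,2),\quad m_4=Y_s(6,4)^{-1}.
\]
Set $T(z)=m_1+\dots+m_4$. The $s$-blocks are $(m_1,m_2),(m_3,m_4)$, and the $l$-blocks are $(m_1),(m_2,m_3),(m_4)$.

\smallskip\noindent
\emph{$G_2$-case.} Divide by $A_s(1,1)$, $A_l(4,2)$, $A_s(7,3)$, $A_s(5,3)$, $A_l(8,4)$, $A_s(11,5)$:
\begin{align*}
m_2&=Y_s(2,2)^{-1}Y_l(1,1),& m_3&=Y_l(7,3)^{-1}Y_s(4,2)Y_s(6,2),\\
m_4&=Y_s(4,2)Y_s(8,4)^{-1},& m_5&=Y_s(6,4)^{-1}Y_s(8,4)^{-1}Y_l(5,3),\\
m_6&=Y_l(11,5)^{-1}Y_s(10,4),& m_7&=Y_s(12,6)^{-1}.
\end{align*}
Set $T(z)=m_1+m_2+m_3+\cS_s(q^2)m_4+m_5+m_6+m_7$. The $l$-blocks are $(m_1)$, $(m_2,m_3)$, $(m_4)$, $(m_5,m_6)$, $(m_7)$. The $s$-blocks are $(m_1,m_2)$, $(m_3,m_4,m_5)$, $(m_6,m_7)$. The middle one is a multiple of $E_2$ at the points $(4,2)$ and $(6,2)$, because $\cS_s(q^{-2})=0$.

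\smallskip
In all cases and for $j=s,l$, the field $T(z)$ is a sum of terms $c\,E_n(\mathbf a)$ with $c\in\cY_{\hat\jmath}$ and $\Delta_n(\mathbf a)\ne0$.

\subsection{Products}
For a monomial $B$ in the $A_j^{\pm1}$ and a monomial $m$ without derivatives, in general position with respect to each other, define $\langle B,m\rangle$ bimultiplicatively by
\[
\langle A_j(x)^{-1},Y_k(u)\rangle=\zeta_j(x/u)^{\delta_{j,k}},\qquad \zeta_j(u)=\cS_j(u/\upsilon_j).
\]
This pairing is symmetric on monomials in the $A_j$. To see this, note that $\zeta_j(u)=\zeta_j(u^{-1})$, and that $\zeta_j(u)=\phi(uq_j)/\phi(u/q_j)$ with $\phi(u)=(1-ut)/(1-u/t)$. For adjacent $j,k$, the product given by \eqref{eq:A} telescopes. Hence $\langle A_j(x)^{-1},A_k(y)^{-1}\rangle$ is the function $\zeta(x/y)$ of the longer of the two nodes, in either order.

Write $T(z)=\sum_Bc_BY_s(z)B$, where each $B$ is a product of inverses of $A$'s. For indeterminates $z_1,\dots,z_N$, set
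\[
\Pi=\sum_{B_1,\dots,B_N}\ \prod_{a\ne b}\langle B_a,Y_s(z_b)\rangle\prod_{a<b}\langle B_a,B_b\rangle\prod_ac_{B_a}Y_s(z_a)B_a,
\]
where $B_a$ runs over the terms of $T(z_a)$. This is the normalized operator product of the $T(z_a)$.

\begin{lemma}\label{lem:prod}
$\Pi\in\cK_s\cap\cK_l$.
\end{lemma}

\begin{proof}
Let $j\in\{s,l\}$, and choose a $j$-block of $T(z_a)$, with top monomial $M_a$, for each $a$. Pass from the tops to the terms $M_aB'_a$, where $B'_a$ is a product of inverses of $A_j$'s. By the symmetry of the pairing, the scalar factor formed by the pairings is multiplied by
\[
\prod_{a\ne b}\langle B_a',M_b\rangle\prod_{a<b}\langle B'_a,B'_b\rangle .
\]
We have $\langle A_j(\upsilon_ju)^{-1},Y_j(u')\rangle=\cS_j(u/u')$ and, by \eqref{eq:cS},
\[
\langle A_j(\upsilon_ju)^{-1},A_j(\upsilon_ju')^{-1}\rangle=\cS_j(u/u')^{-1}\cS_j(u'/u)^{-1}.
\]
So this multiplier consists exactly of the factors of $c_J$ that join points of different blocks. The chosen blocks therefore combine into a multiple of a single $E_n(\mathbf a)$ with $\Delta_n(\mathbf a)\ne0$.
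\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}
Take $N=n+2m$, and name the variables $u_1,\dots,u_n$ and $z_1,w_1,\dots,z_m,w_m$. For $k=1,\dots,m$ in turn, expand by $w_k=\hbar_sz_ke^h$ and take the coefficient of $h^{-1}$. The result lies in $\cK_s\cap\cK_l$ by Lemma \ref{lem:prod} and Proposition \ref{prop:deg}.

Let us find its top. The terms containing $m_1(z_k)m_1(w_k)$ or $m_1(z_k)m_2(w_k)$ have no pole at $w_k=\hbar_sz_k$, and they disappear. The terms containing $m_2(z_k)m_1(w_k)$ have a simple pole, coming from $\cS_s(z_k/w_k)$. Every other choice for the $k$-th pair has weight $<2\varpi_s-\alpha_s$. Finally, $m_2(z_k)m_1(\hbar_sz_k)$ equals $Y_l(\upsilon_sz_k)$ up to a unit of $\cY'$. After dividing by these units and by a non-zero rational function, we obtain an element of $\cK_s\cap\cK_l$ with top
\[
Y_s(u_1)\cdots Y_s(u_n)\,Y_l(\upsilon_sz_1)\cdots Y_l(\upsilon_sz_m).
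\]
Its iterated Laurent coefficients at points of $\Gamma$ lie in $\cK_s\cap\cK_l$, again by Proposition \ref{prop:deg}. Up to non-zero scalars, their tops include all monomials in the $\partial^kY_s(a)$ and $\partial^kY_l(a)$.\qed

\section{The basis theorem}\label{sec:basis}

\begin{theorem}\label{thm:basis}
Taking the dominant part is a bijection $\bW_{q,t}(\g)\to\cP$. The field $F(M)$ whose dominant part is the monomial $M$ has top $M$.
\end{theorem}

\begin{proof}
Injectivity follows from Theorem \ref{thm:kernel} and Corollary \ref{cor:top}. Let $M$ be a dominant monomial of weight $\Lambda$. We work with elements whose weights are $\le\Lambda$. The \emph{depth} of $\Lambda-\sum_ik_i\alpha_i$ is $\sum_ik_i$, and $G[N]$ denotes the part of $G$ of depth $N$. By Corollary \ref{cor:top},
\begin{equation}\label{eq:depth}
\text{if $G\in\cK_j$ vanishes in depth $<N$, then $G[N]\in\cP_j$.}
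\end{equation}
We construct $F[0]=M,\ F[1],\ F[2],\dots$ such that $F[N]$ has no dominant monomial for $N>0$, and such that the following holds for every $N$:
\begin{itemize}
\item[$(*)_N$] for each $j$, some $G_j\in\cK_j$ agrees with $F$ in depth $\le N$.
\end{itemize}
Proposition \ref{prop:one}(i) gives $(*)_0$. Assume $(*)_{N-1}$.

\smallskip\noindent
(1) For $i\ne j$, some $G\in\cK_i\cap\cK_j$ agrees with $F$ in depth $\le N-1$. Indeed, suppose that $G\in\cK_i\cap\cK_j$ agrees with $F$ in depth $<d$, where $d\le N-1$. Applying \eqref{eq:depth} to $G_i-G$ and $G_j-G$, we get $F[d]-G[d]\in\cP_i\cap\cP_j$. By Proposition \ref{prop:two}, we can correct $G$ in depth $d$.

\smallskip\noindent
(2) For such a $G$, \eqref{eq:depth} gives $G_i[N]-G[N]\in\cP_i$ and $G_j[N]-G[N]\in\cP_j$. Hence a monomial which is neither $i$-dominant nor $j$-dominant has the same coefficient in $G_i[N]$ and in $G_j[N]$. We may thus define $F[N]$ as follows. A dominant monomial gets the coefficient $0$. Any other monomial gets its coefficient in $G_j[N]$, for any $j$ such that it is not $j$-dominant. Then $F[N]-G_j[N]\in\cP_j$ for all $j$. Adding to $G_j$ the blocks of Proposition \ref{prop:one}(i), we obtain $(*)_N$.

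\smallskip\noindent
(3) It remains to see that the process stops. Let $H$ be the convex hull of $\mathsf W\Lambda$. It contains every dominant weight $\le\Lambda$. Let $\mu$ be a weight of $F$ with $\langle h_j,\mu\rangle<0$, and let $\nu$ be the largest weight of $F$ in $\mu+\Z\alpha_j$. Proposition \ref{prop:one}(ii), applied to $G_j$, shows that $\nu>\mu$ and that $\mu$ lies on the segment $[\nu,s_j\nu]$. By induction on the depth, all weights of $F$ lie in $H$. So $F$ is a finite sum.

Now take $N$ larger than the depth of every weight in $H$, and discard from $G_j$ the classes modulo $\Z\alpha_j$ which contain no weight of $F$. By Proposition \ref{prop:one}(ii), the remaining weights of $G_j$ lie in $H$. Hence $G_j=F$, and $F\in\cW$.
\end{proof}

We set $T_i=F(Y_i(1))$. The construction also controls which monomials occur.

\begin{lemma}\label{lem:supp}
Let $M$ be a product of variables $Y_i(q^at^{-b})$ with $a,b\ge0$. Then the content of every monomial of $F(M)$ is $M$ times a product of factors $A_j(q^at^{-b})^{-1}$ with $a\ge\sfd_j$ and $b\ge1$.
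\end{lemma}

\begin{proof}
In a content of this form, every variable with a positive exponent lies at a point $q^at^{-b}$ with $a,b\ge0$. This follows from \eqref{eq:A} and $-\sfc_{i,j}\le\sfd_j$. So the class of such contents is preserved when we pass from a $j$-dominant monomial to the block of Proposition \ref{prop:one}(i). The $G_j$ above are built from $M$ by this operation alone, and each monomial of $F$ occurs in some $G_j$.
\end{proof}

All of this is defined over $\mathbb Q(q,t)$. We may therefore take for $q,t$ algebraically independent complex numbers with $|q|<1<|t|$. Operator products of fields are then meromorphic in the ratios of their arguments, and $\bW_{q,t}(\g)$ is closed under taking their Laurent coefficients; that is, it is a deformed chiral algebra \cite{FR98}.

\begin{corollary}\label{cor:gen}
$\bW_{q,t}(\g)$ is spanned by the iterated Laurent coefficients of the operator products $T_{i_1}(z_1)\cdots T_{i_n}(z_n)$, $n\ge0$, at points $z_k\in z\Gamma$.
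\end{corollary}

\begin{proof}
Such a product has top $\gamma\cdot Y_{i_1}(z_1)\cdots Y_{i_n}(z_n)$ for a non-zero meromorphic function $\gamma$. The Laurent coefficients of $\gamma^{-1}T_{i_1}(z_1)\cdots T_{i_n}(z_n)$ are linear combinations of those of the product. Up to scalars, their tops include all dominant monomials. Now use Corollary \ref{cor:top} and induction on dominant weights.
\end{proof}

\section{Specializations}\label{sec:spec}

\subsection{Flatness}
We call an expansion \emph{full} if $\iota(\K)$ contains a series of order one, and every homogeneous element of $\ov\cP$ is the limit of a regular element of $\cP$ of the same weight. We say that a datum has \emph{enough fields} if every non-zero homogeneous element of $\cP$ is the top of an element of $\cW$. The generic datum has enough fields by Theorem \ref{thm:basis}.

\begin{proposition}\label{prop:flat}
Let $\iota$ be a full expansion from a datum with enough fields. Then $\ov\cW$ is the set of limits of regular elements of $\cW$, and the second datum has enough fields.
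\end{proposition}

\begin{proof}
Limits lie in $\ov\cW$ by Proposition \ref{prop:deg}. We show, by induction on the dominant weight $\Lambda$, that each non-zero $\ov D\in\ov\cP$ of weight $\Lambda$ is the top of the limit of a regular element of $\cW$ with weights $\le\Lambda$. By Corollary \ref{cor:top}, this implies both assertions.

Lift $\ov D$ to a regular $D\in\cP$, and take $F\in\cW$ with top $D$. If $\iota(F)$ has a pole, then its leading coefficient lies in $\ov\cW$ and has weights $<\Lambda$. By the induction hypothesis and Corollary \ref{cor:top}, this coefficient is the limit of a regular element of $\cW$ with weights $<\Lambda$. Subtracting a scalar multiple of that element lowers the order of the pole and does not change the top. After finitely many steps, $F$ is regular.
\end{proof}

We apply this to the three full expansions $t=e^h$, $q=e^h$ and $q=\epsilon e^h$ of the generic datum. We refer to them as $t=1$, $q=1$ and $q=\epsilon$.

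\begin{lemma}\label{lem:neg}
Suppose that $M=Y_i(1)$ and the expansion is $t=1$, or that $M$ is a product of variables $Y_i(q^a)$ with $a\ge0$ and the expansion is $q=1$ or $q=\epsilon$. Then $F(M)$ is regular. Its limit is the unique element of $\ov\cW$ with dominant part $\ov M$.
\end{lemma}

\begin{proof}
Consider a content other than $M$, written as in Lemma \ref{lem:supp}. For $t=1$, choose a factor $A_j(q^at^{-b})^{-1}$ with $a+\sfd_j$ maximal. It contributes $Y_j(q^{a+\sfd_j})^{-1}$ to the specialized content. All positive contributions lie at smaller powers of $q$, so this factor is not cancelled. For $q=1$ or $q=\epsilon$, choose a factor with $b$ maximal, and argue in the same way with powers of $t^{-1}$.

Hence no coefficient of $\iota(F(M)-M)$ contains a dominant monomial. If $\iota(F(M))$ had a pole, its leading coefficient would be a non-zero element of $\ov\cW$ with zero dominant part. This contradicts Corollary \ref{cor:top}, which also gives the uniqueness.
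\end{proof}

\subsection{The three character rings}
In each case below, the spectral parameters range over $\ov\Gamma$.

\smallskip\noindent
\emph{The case $t=1$.} Here \eqref{eq:A} is the usual monomial $A_{j,a}$. By \cite{FR99,FM01}, the $q$-character map identifies $K(\mathscr C_{\hg})$ with
\begin{equation}\label{eq:int}
\bigcap_{j\in I}\Z\bigl[Y_k(a)^{\pm1}\ (k\ne j),\ Y_j(a)(1+A_j(a\upsilon_j)^{-1})\bigr],
\end{equation}
and the character of the $i$-th fundamental module has dominant part $Y_i(a)$.

\smallskip\noindent
\emph{The case $q=1$.} Here $A_j(a)=Y_j(at)Y_j(at^{-1})\prod_{i\ne j}Y_i(a)^{\sfc_{i,j}}$. The ring \eqref{eq:int} is now $\mathfrak K(\g)$, and the fundamental folded characters are its elements with dominant part $Y_i(a)$ \cite{FHR22,KO22}.

\smallskip\noindent
\emph{The case $q=\epsilon$, $r>1$.} Put $\omega=\epsilon^2$ and $\tau=-t^{-1}$. For a short node $i$, let $\delta_i\ge1$ be its distance to the nearest long node. Define
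\[
Z_i(a)=Y_i(a),\qquad B_i(a)=A_i(a)\qquad\text{for long $i$},
\]
\[
Z_i(a)=\prod_{s=0}^{r-1}Y_i(a\epsilon^{(r-1)\delta_i}\omega^s),\qquad
B_i(a)=\prod_{s=0}^{r-1}A_i(a\epsilon^{(r-1)(\delta_i-1)}\omega^s)\qquad\text{for short $i$}.
\]
For short $i$, these depend only on $a^r$. Using $\epsilon^r=-1$ in \eqref{eq:A}, we get
\[
B_i(a)=Z_i(a\tau)Z_i(a\tau^{-1})\prod_{k\text{ adjacent to }i}Z_k(a)^{-1},
\]
except that $Z_k(a)$ is replaced by $\prod_sZ_k(a\omega^s)$ when $i$ is short and $k$ is long. These are the root monomials of the twisted algebra $U'_\tau({}^L\hg)$. It has type $A_{2n-1}^{(2)}$, $D_{n+1}^{(2)}$, $E_6^{(2)}$, $D_4^{(3)}$ for $\g=B_n,C_n,F_4,G_2$, respectively. By \cite{H10}, the twisted character map embeds $K(\mathscr C_{{}^L\hg})$ into
\begin{equation}\label{eq:tw}
\bigcap_{j\in I}\Z\bigl[Z_k(a)^{\pm1}\ (k\ne j),\ Z_j(a)(1+B_j(a\tau)^{-1})\bigr],
\end{equation}
and the character of the $i$-th fundamental module has dominant part $Z_i(a)$.

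\begin{theorem}\label{thm:limits}\hfill
\begin{enumerate}[{\rm (i)}]
\item At $t=1$ \textup{(}resp.\ $q=1$\textup{)}, the field $T_i$ is regular, and its limit is the $i$-th fundamental $q$-character \textup{(}resp.\ folded character\textup{)}. The limits of regular elements of $\bW_{q,t}(\g)$ form the differential algebra freely generated by the shifts of these characters. The limits without derivatives form $\ov\K\otimes K(\mathscr C_{\hg})$ \textup{(}resp.\ $\ov\K\otimes\mathfrak K(\g)$\textup{)}.
\item Let $r>1$. Put $T_i^\vee=T_i$ for long $i$, and $T_i^\vee=F(Y_i(1)Y_i(q^2)\cdots Y_i(q^{2r-2}))$ for short $i$. At $q=\epsilon$, the field $T^\vee_i$ is regular, and its limit is the twisted character of an $i$-th fundamental module of $U'_\tau({}^L\hg)$. The limits of regular elements of $\bW_{q,t}(\g)$ which are Laurent polynomials in the $Z_i(a)$ form $\ov\K\otimes K(\mathscr C_{{}^L\hg})$.
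\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:flat}, the space of limits is $\ov\cW$ in each case.

(i) By \eqref{eq:classical}, $\ov\cW$ is a differential subalgebra of $\ov\cY$. It is graded by the number of derivatives, and its part of degree zero is the $\ov\K$-span of \eqref{eq:int}. Lemma \ref{lem:neg} identifies the limit of $T_i$. The monomials in the fundamental characters and their derivatives have as tops the dominant monomials, each exactly once. By Corollary \ref{cor:top}, they form a basis of $\ov\cW$.

(ii) We first show that the $j$-th ring in \eqref{eq:tw} is contained in $\ov\cK_j$. For long $j$ we have $\bar q_j=-1$ and $\bar\upsilon_j=\tau$, so this follows from \eqref{eq:classical}.

Let $j$ be short, and let $u_1,\dots,u_m$ be indeterminates. Evaluate $E_{rm}$ at the points $u_k\epsilon^{(r-1)\delta_j}\omega^s$ with $1\le k\le m$ and $0\le s<r$. There $\Delta_{rm}\ne0$, and $\cS_j$ has no pole. Since $\cS_j(\omega^{-1})=0$, we have $c_J=0$ unless $J$ is a union of orbits of $\omega$. For such a $J$ we have $c_J=1$, because $\prod_s\cS_j(u\omega^s)=1$. So the value of $E_{rm}$ is
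\[
\prod_{k=1}^mZ_j(u_k)\bigl(1+B_j(u_k\tau)^{-1}\bigr).
\]
By Proposition \ref{prop:deg}, we may specialize the $u_k$ to arbitrary points of $\ov\Gamma$. This proves the inclusion.

Thus all twisted characters lie in $\ov\cW$, and Lemma \ref{lem:neg} identifies the limit of $T_i^\vee$. Finally, let $G\in\ov\cW$ be a Laurent polynomial in the $Z_i(a)$. By Corollary \ref{cor:top}, its components of maximal weight are polynomials in the $Z_i(a)$. We remove them by subtracting products of fundamental twisted characters, and conclude by induction on dominant weights.
\end{proof}

\section{The conformal limit}\label{sec:conf}

\subsection{Statement}
Let $\beta$ be an indeterminate, and let
\[
\pi=\C(\beta)[\,y_i^{(n)}\mid i\in I,\ n\ge0\,]
\]
be the Heisenberg vertex algebra, graded by $\deg y_i^{(n)}=n+1$. Put $y_i(x)=\sum_ny_i^{(n)}x^n/n!$ and $\mathsf a_j=\sum_i\sfc_{i,j}y_i$. Starting from the generic datum, define $\jmath\colon\cY\to\pi((h))$ by
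\[
q=e^h,\qquad t=e^{\beta h},\qquad Y_i(e^x)=\exp(h\,y_i(x)).
\]
Let $\mathbf L\subset\pi$ consist of $0$ and the leading coefficients of the $\jmath(F)$ with $F\in\bW_{q,t}(\g)$. Since $\jmath(\K)$ is dense in $\C(\beta)((h))$, this is a $\C(\beta)$-subspace. For the same reason, it contains the leading coefficients of all $\C(\beta)((h))$-linear combinations of the $\jmath(F)$.

The conformal screening operators, in the coordinate $\log z$, are
\[
\sfQ_j(P)=\Res_{x=0}\ P\Big|_{y_j(u)\mapsto y_j(u)+\beta\coth\frac{u-x}2}\ \exp\Bigl(\frac1{2\sfd_j}\int_0^x\mathsf a_j\Bigr)dx .
\]
The operator $\sfQ_j$ maps $\pi_{\le N}$ to $\pi_{\le N-1}$. Its associated graded operator is obtained by replacing $\coth\frac{u-x}{2}$ with $\frac2{u-x}$, and it is the usual screening operator. The joint kernel of the graded operators is the principal $\cW$-algebra $\cW_\beta(\g)$ at generic level. By Feigin and Frenkel \cite{FF96b}, it has the character of a differential polynomial ring whose generators have the degrees of the basic $\mathsf W$-invariant polynomials $p_1,\dots,p_{|I|}$. Put $d_N=\dim\cW_\beta(\g)_{\le N}$. Then
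\begin{equation}\label{eq:upper}
\dim\Bigl(\pi_{\le N}\cap\bigcap_j\ker\sfQ_j\Bigr)\le d_N .
\end{equation}

\begin{theorem}\label{thm:conformal}
We have $\mathbf L=\bigcap_j\ker\sfQ_j$, and the associated graded space of $\mathbf L$ is $\cW_\beta(\g)$.
\end{theorem}

\subsection{Additive data}
An \emph{additive datum} is a field $\K$ with an additive subgroup $\Gamma$ and elements $\varepsilon_1,\varepsilon_2\in\Gamma$ such that $\eta_j=2\sfd_j\varepsilon_1-2\varepsilon_2\ne0$ for all $j$. We define $\cY$, $A_j$, $E_n$, $\cK_j$ and $\cW$ as before, with the following changes. Multiplication by $q^at^b$ becomes translation by $a\varepsilon_1+b\varepsilon_2$, and
\[
\cS_j(u)=\frac{(u+2\sfd_j\varepsilon_1)(u-2\varepsilon_2)}{u(u+\eta_j)},\qquad \Delta_n=\prod_{p\ne p'}(z_{p'}-z_p-\eta_j).
\]
We need two full expansions.
\begin{itemize}
\item $\iota_1$ goes from the generic datum to the additive datum $(\C(\beta),\Z+\Z\beta,1,\beta)$. It is given by $q=e^h$, $t=e^{\beta h}$ and $\partial^nY_i(q^at^b)\mapsto h^{-n}\partial^nY_i(a+b\beta)$.
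\item $\iota_2$ goes from this additive datum to $(\C,\Z,1,0)$. It is given by $\beta=h$.
\end{itemize}

\begin{lemma}\label{lem:add}
Propositions \ref{prop:one}, \ref{prop:deg} and \ref{prop:flat} hold for additive data and for the expansions $\iota_1$ and $\iota_2$.
\end{lemma}

\begin{proof}
The proofs use only Lemma \ref{lem:res}, (D1) and (D2). These hold additively by the same arguments. For $\iota_1$, use the coordinates $z_p=e^{hs_p}$, and replace $\Delta_n$ with $h^{-n(n-1)}\Delta_n$. Then $\cS_j$ and $\Delta_n$ reduce modulo $h$ to their additive versions, and the hyperplanes are the additive ones. The factor $g_n$ in \eqref{eq:res} is a product of $4n-6$ terms vanishing at $h=0$ and a regular factor. As $4n-6=n(n-1)-(n-2)(n-3)$, it remains regular after the rescaling.
\end{proof}

Introduce variables $\xi_i^{(n)}$ of degree $n+1$, and put $\xi_i(s)=\sum_n\xi_i^{(n)}s^n/n!$. For an additive datum, let $\rho\colon\cY\to\K[[\xi]]$ be given by $Y_i(s)\mapsto\exp\xi_i(s)$. Let $\rho_N$ be its truncation modulo the terms of degree $>N$.

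\begin{lemma}\label{lem:lower}
For the additive datum $(\C(\beta),\Z+\Z\beta,1,\beta)$, we have $\dim\rho_N(\cW)\ge d_N$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:add}, applied first to $\iota_1$ and then to $\iota_2$, every element of $\cW$ for the datum $(\C,\Z,1,0)$ is a limit at $\beta=0$. Linear independence is an open condition, so it suffices to prove the bound for $(\C,\Z,1,0)$.

For this datum, \eqref{eq:classical} shows that $\cW$ is a differential algebra. It contains the fundamental $q$-characters $\chi_i$, with $Y_k(q^m)$ read as $Y_k(m)$. The automorphism $\theta_c\colon\xi_i^{(n)}\mapsto c^n\xi_i^{(n)}$ preserves degrees. As $c\to0$,
\[
c^{-n}\,\theta_c\,\rho(\partial^n\chi_i)\longrightarrow\partial_s^n\,\mathrm{ch}_i(e^{\xi(s)})\big|_{s=0},
\]
where $\mathrm{ch}_i$ is the ordinary character of the $i$-th fundamental module. By openness again, it suffices to bound the truncation of the algebra generated by these limits.

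The $\mathrm{ch}_i$ generate $\C[\mathsf P]^{\mathsf W}$, and this ring contains elements congruent to the $p_k(\xi^{(0)})$ modulo degree $>N$. So the truncated algebra contains the truncations of all polynomials in the $\partial^np_k$. The $\partial^np_k$ are algebraically independent, and homogeneous of degree $n+\deg p_k$. This gives the bound $d_N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conformal}}
We first show that $\mathbf L\subset\ker\sfQ_j$. For the sign $+$, we have
\[
\log f(e^{x-u})=\beta h\coth\tfrac{u-x}2+O(h^2),\qquad \log A_j(e^x)=h\,\mathsf a_j(x)+O(h^2).
\]
Equation \eqref{eq:S} has the formal solution given by
\[
\log S(e^x)=\int_0^x\frac{\partial}{2\sinh(\sfd_jh\partial)}\log A_j=\frac1{2\sfd_j}\int_0^x\mathsf a_j+O(h).
\]
Substitute it into \eqref{eq:screen}. The leading term of $\sfS_j^+(F)=0$ then says that $\sfQ_j$ kills the leading coefficient of $\jmath(F)$.

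For the converse, put $\xi_i^{(n)}=h^{n+1}y_i^{(n)}$. This identifies $\C(\beta)[[h,\xi]]$ with $\prod_kh^k\pi_{\le k}$, the power of $h$ on the right being the total degree in $(h,\xi)$ on the left. If $F$ is regular for $\iota_1$, with limit $\ov F$, then $\jmath(F)$ lies in $\C(\beta)[[h,\xi]]$, and its value at $h=0$ is $\rho(\ov F)$.

Fix $N$. By Lemmas \ref{lem:add} and \ref{lem:lower}, for each $0\le k\le N$ there are $d_{N-k}$ regular fields $F_{k,\alpha}\in\bW_{q,t}(\g)$ such that the $\rho_{N-k}(\ov F_{k,\alpha})$ are linearly independent. The elements $h^k\jmath(F_{k,\alpha})$ are then linearly independent modulo total degree $>N$, as one sees by looking at the smallest $k$ occurring in a relation. Filter their span by total degree. The $k$-th graded piece embeds in $\mathbf L\cap\pi_{\le k}$. Hence
\[
\sum_{k=0}^N\dim(\mathbf L\cap\pi_{\le k})\ \ge\ \sum_{k=0}^Nd_k .
\]
Together with \eqref{eq:upper}, this gives $\dim(\mathbf L\cap\pi_{\le k})=d_k$ for every $k$, and both assertions follow.\qed

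\subsection{Ending Remark}\label{subsec:end}
Two questions are left open. First, \cite[Conjecture 1]{FR98} also asks that the coefficient of each term of $T_i$ without derivatives specialize to a positive integer at $t=1$. Distinct monomials can have the same limit in non simply-laced types, and Theorem \ref{thm:limits} controls only their sum. Second, the inverses of $\sfC(q,1)$ and $\sfC(1,t)$ govern the singularities of R-matrices, for quantum affine algebras and for quiver Hecke algebras respectively (see \cite{KO23}). It is natural to ask whether the inverse of $\sfC(q,t)$ gives in the same way the orders of the poles of $T_i(z)T_j(w)$.

\begin{thebibliography}{AKOS96}

\bibitem[AKOS96]{AKOS96} H. Awata, H. Kubo, S. Odake and J. Shiraishi, \emph{Quantum $\mathcal W_N$ algebras and Macdonald polynomials}, Comm. Math. Phys. \textbf{179} (1996), 401--416.

\bibitem[BP98]{BP98} P. Bouwknegt and K. Pilch, \emph{On deformed $\mathcal W$-algebras and quantum affine algebras}, Adv. Theor. Math. Phys. \textbf{2} (1998), 357--397.

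\bibitem[FF96a]{FF96a} B. Feigin and E. Frenkel, \emph{Quantum $\mathcal W$-algebras and elliptic algebras}, Comm. Math. Phys. \textbf{178} (1996), 653--678.

\bibitem[FF96b]{FF96b} B. Feigin and E. Frenkel, \emph{Integrals of motion and quantum groups}, Lecture Notes in Math. \textbf{1620}, Springer, 1996, 349--418.

\bibitem[FJM22]{FJM22} B. Feigin, M. Jimbo and E. Mukhin, \emph{Combinatorics of vertex operators and deformed $W$-algebra of type $D(2,1;\alpha)$}, Adv. Math. \textbf{403} (2022).

\bibitem[FH11]{FH11} E. Frenkel and D. Hernandez, \emph{Langlands duality for finite-dimensional representations of quantum affine algebras}, Lett. Math. Phys. \textbf{96} (2011), 217--261.

\bibitem[FHR22]{FHR22} E. Frenkel, D. Hernandez and N. Reshetikhin, \emph{Folded quantum integrable models and deformed $\mathcal W$-algebras}, Lett. Math. Phys. \textbf{112} (2022).

\bibitem[FM01]{FM01} E. Frenkel and E. Mukhin, \emph{Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras}, Comm. Math. Phys. \textbf{216} (2001), 23--57.

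\bibitem[FR98]{FR98} E. Frenkel and N. Reshetikhin, \emph{Deformations of $\mathcal W$-algebras associated to simple Lie algebras}, Comm. Math. Phys. \textbf{197} (1998), 1--32.

\bibitem[FR99]{FR99} E. Frenkel and N. Reshetikhin, \emph{The $q$-characters of representations of quantum affine algebras and deformations of $\mathcal W$-algebras}, Contemp. Math. \textbf{248} (1999), 163--205.

\bibitem[H04]{H04} D. Hernandez, \emph{Algebraic approach to $q,t$-characters}, Adv. Math. \textbf{187} (2004), 1--52.

\bibitem[H10]{H10} D. Hernandez, \emph{Kirillov--Reshetikhin conjecture: the general case}, Int. Math. Res. Not. (2010), 149--193.

\bibitem[JO26]{JO26} W.-S. Jung and S.-j. Oh, \emph{Folding of cluster algebras}, arXiv:2611.17677.

\bibitem[KO22]{KO22} M. Kashiwara and S.-j. Oh, \emph{The $(q,t)$-Cartan matrix specialized at $q=1$ and its applications}, Math. Z. \textbf{303} (2023).

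\bibitem[KO23]{KO23} M. Kashiwara and S.-j. Oh, \emph{$t$-quantized Cartan matrix and R-matrices for cuspidal modules over quiver Hecke algebras}, arXiv preprint, February 2023.

\bibitem[Kim20]{Kim20} T. Kimura, \emph{Integrating over quiver variety and BPS/CFT correspondence}, Lett. Math. Phys. \textbf{110} (2020), 1237--1255.

\bibitem[KP18a]{KP18a} T. Kimura and V. Pestun, \emph{Quiver W-algebras}, Lett. Math. Phys. \textbf{108} (2018), 1351--1381.

\bibitem[KP18b]{KP18b} T. Kimura and V. Pestun, \emph{Fractional quiver W-algebras}, Lett. Math. Phys. \textbf{108} (2018), 2425--2451.

\bibitem[Nek16]{Nek16} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, J. High Energy Phys. 2016, no.~3, 181.

\bibitem[Oh26]{Oh26} S.-j. Oh, \emph{Folding of $\mathfrak d$-invariants via $F$-invariants with applications to quiver Hecke KR-modules}, arXiv:2611.20611.

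\end{thebibliography}

\end{document}
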